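\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[left=3.2cm,right=3.2cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\oo}{\omega}
\newcommand{\omg}{{\omega_1}}
\newcommand{\uhr}{{\upharpoonright}}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\MM}{\mathfrak M}
\newcommand{\fA}{\mathfrak A}
\newcommand{\ve}{\varepsilon}
\newcommand{\cat}{{}^\frown}
\DeclareMathOperator{\htt}{ht}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\dom}{dom}

\title[Minimal linear orders of size $\aleph_2$]{Minimal linear orders of size $\aleph_2$ and the GCH}
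\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E35, 03E05, 03E55, 06A05}
\keywords{minimal linear order, Aronszajn tree, GCH, iterated forcing, promise}

\begin{document}

\begin{abstract}
A linear order is \emph{minimal} if it embeds into each of its suborders of the same size. Using ladder system uniformization on trees, J. Moore found a model of CH in which $\omg$ and $-\omg$ are the only minimal orders of size $\aleph_1$. We prove the corresponding theorem for $\aleph_2$. Starting from a cardinal $\kappa$ that is $\kappa^+$-supercompact, we build a model of GCH in which every linear order of size $\aleph_2$ either contains $\oo_2$ or $-\oo_2$, or has $2^{\aleph_2}$ suborders of size $\aleph_2$ none of which embeds into another. The main step shows that certain countably closed posets, which add subtrees to $\aleph_2$-Aronszajn trees, can be iterated without adding subsets of $\omg$.
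\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

An infinite linear order is \emph{minimal} if it embeds into each of its suborders of the same cardinality. Every infinite cardinal $\kappa$ and its reverse $-\kappa$ are minimal, and one would like to know whether there must be other examples. Under GCH, any other minimal order of size $\aleph_1$ or $\aleph_2$ comes from an Aronszajn tree. The following is known.

\begin{enumerate}[(I)]
\item Under PFA, all sets of reals of size $\aleph_1$ and all Countryman lines are minimal \cite{baum,AS}. A minimal Countryman line also exists under $\diamondsuit$ \cite{CEM}.
\item It is consistent with CH that $\pm\omg$ are the only minimal orders of size $\aleph_1$ \cite{moore}, even in the presence of a Suslin tree \cite{soukupS}.
\item If $V=L$, then there is a minimal $\kappa^+$-Countryman line for every infinite $\kappa$ \cite{CEM}. More examples of size $\aleph_2$ and above appear in \cite{shalev,LR}.
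\end{enumerate}

Moore derived (II) from the uniformization of ladder system colourings on Aronszajn trees. D. Soukup developed the theory of these uniformizations in \cite{soukup}, and ended by asking what a version at $\aleph_2$ might say about minimal orders of size $\aleph_2$. We settle the underlying problem about linear orders, although our route does not pass through uniformization.

\begin{thm}\label{thm:main}
Assume GCH and let $\kappa$ be $\kappa^+$-supercompact. In some forcing extension GCH holds, $\kappa=\aleph_2$, and every linear order $L$ of size $\aleph_2$ satisfies one of the following.
\begin{enumerate}
\item $L$ contains a copy of $\oo_2$ or of $-\oo_2$.
\item $L$ has $2^{\aleph_2}$ suborders of size $\aleph_2$, none of which embeds into another.
\end{enumerate}
\end{thm}

An order that satisfies (2) is not minimal, and a minimal order that satisfies (1) is isomorphic to $\oo_2$ or $-\oo_2$. Together with (III), this gives:

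\begin{cor}
Relative to a supercompact cardinal, the statement that $\oo_2$ and $-\oo_2$ are the only minimal linear orders of size $\aleph_2$ is independent of $\mathrm{ZFC}+\mathrm{GCH}$.
\end{cor}

The difficulty lies in the cardinal arithmetic. Under PFA the dichotomy holds simply because $2^{\aleph_1}=\aleph_2$ and there are no $\aleph_2$-Aronszajn trees. Under CH such trees exist \cite{specker}, and each of them has to be dealt with. We prove the following.

\begin{thm}\label{thm:trees}
In the model of Theorem \ref{thm:main}, every Hausdorff $\aleph_2$-Aronszajn tree has $\aleph_3$ subtrees such that there is no club map from any one of them to another.
\end{thm}

Two earlier results are close in spirit. Lamei Ramandi and Moore \cite{LRM} found a model of CH in which no order is minimal among the non-$\sigma$-scattered ones. For orders of size $\aleph_2$, a single non-$\sigma$-scattered suborder of size $\aleph_1$ refutes that kind of minimality, but says nothing about ours. Inamdar and Rinot \cite{IR} showed that if there is an $\aleph_2$-Aronszajn line, then there is one with no $\aleph_2$-Countryman suborder. Their theorem produces particular lines, while ours must apply to all of them.

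\subsubsection*{Adding subtrees}
Section \ref{sec:lines} reduces Theorem \ref{thm:main} to Theorem \ref{thm:trees}. In Section \ref{sec:forcing} we define a poset that prunes a tree by removing a sparse generic set of nodes, and we iterate it $\aleph_3$ times. Conditions carry \emph{promises}, a device from Shelah's forcing for specializing trees without adding reals (see \cite[Chapter V]{shelah} and \cite{AS,moore}). Our promises have a different form from those.

\subsubsection*{Preserving the GCH}
Sections \ref{sec:runs}--\ref{sec:dist} show that the iteration adds no subsets of $\omg$. The theory of proper forcing does not lift to such iterations in general \cite[Appendix, \S3]{shelah}. We construct a master condition for a supercompactness embedding, one coordinate at a time, out of the generic for a L\'evy collapse. Most of the work goes into proving that the outcome is generic. The use of a large cardinal to split branches comes from Laver and Shelah \cite{LS}. The use of $\diamondsuit$ to control supports of size $\aleph_1$ has precedents in \cite{eisworth,RS}. Asper\'o and Golshani \cite{AG} take a different approach to $\aleph_2$-trees and GCH, with side conditions and a forcing that adds subsets of $\omg$; we do not use their results.

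Section \ref{sec:problems} lists some open problems.

\subsection*{Notation and terminology}
Stronger conditions are smaller. An \emph{$\aleph_2$-Aronszajn tree} is a tree of height $\oo_2$ with levels of size at most $\aleph_1$ and no cofinal branch. It is \emph{Hausdorff} if nodes of limit height are determined by their predecessors. A \emph{subtree} is a downward closed set that meets every level. A \emph{club map} from $S$ to $S'$ is a level preserving and order preserving function $\bigcup_{\alpha\in C}S_\alpha\to S'$, where $C\subseteq\oo_2$ is a club. It need not be injective. For a set $u$ of nodes, $u\uhr\beta$ is the part of $u$ below level $\beta$, and $u$ \emph{occupies} the levels that it meets. We write $S^2_0=\{\alpha<\oo_2:\cf\alpha=\oo\}$.

\section{From linear orders to trees}\label{sec:lines}

The next proof combines the diagonalization of Dushnik and Miller \cite{DM} with the passage from lines to trees used in \cite{moore}.

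\begin{prop}\label{prop:lines}
GCH and the conclusion of Theorem \ref{thm:trees} imply the dichotomy of Theorem \ref{thm:main}.
\end{prop}

\begin{proof}
Suppose that $L=(\oo_2,\prec)$ contains neither $\oo_2$ nor $-\oo_2$. Then every subset of $L$ has cofinality and coinitiality at most $\aleph_1$. For $\alpha\le x<\oo_2$, let $c_\alpha(x)\in 2^\alpha$ be the characteristic function of $\{y<\alpha:y\prec x\}$. These functions form a Hausdorff tree $T$ of height $\oo_2$.

A cofinal branch of $T$ would define an initial segment $I$ of $L$. Take $\alpha$ such that $I\cap\alpha$ is cofinal in $I$ and $\alpha\setminus I$ is coinitial in $L\setminus I$. Some $x\ge\alpha$ lies strictly between these two sets, which is absurd. So $T$ has no cofinal branch.

\textbf{Case 1.} Some level $T_\alpha$ has size $\aleph_2$. Then there is $Y\subseteq L\setminus\alpha$ of size $\aleph_2$, any two points of which are separated by a point of $\alpha$. For an increasing partial function $f$ from $Y$ to $Y$, let
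\[R_f=\{(d,e)\in\alpha^2:\exists y\in\dom f\ (y\prec d\text{ and }e\prec f(y))\}.\]
Given $R\subseteq\alpha^2$ and $e<\alpha$, there is at most one $y$ for which some $f,g$ satisfy $R_f=R_g=R$ and $f(y)\prec e\prec g(y)$. Indeed, suppose that $y\prec y'$ have witnesses $f,g$ and $f',g'$, and take $d<\alpha$ between them. Then $(d,e)\in R_g\setminus R_{f'}$, a contradiction. As $2^{\aleph_1}=\aleph_2$, we get functions $f_\nu$ $(\nu<\oo_2)$ such that every increasing partial $f$ agrees with some $f_\nu$ at all but $\aleph_1$ points of $\dom f$.

Choose distinct $y_\iota\in Y$ $(\iota<\oo_2)$ with $y_\iota\notin\{f_\nu(y_\mu):\nu,\mu<\iota\}$, and let $Z$ be the set of these points. If $f$ is an increasing partial function from $Z$ to $Z$, then $f(y_\mu)=y_\iota$ implies $\iota\le\mu$, with at most $\aleph_1$ exceptions. The same holds for $f^{-1}$, so $f$ moves at most $\aleph_1$ points. Split $Z$ into $\aleph_2$ pieces of size $\aleph_2$. Unions of pieces, indexed by the members of a $\subseteq$-antichain of size $2^{\aleph_2}$ in $\mathcal P(\oo_2)$, witness (2).

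\textbf{Case 2.} $T$ is Aronszajn. For $t\in T$ choose $x_t\ge\htt(t)$ with $c_{\htt(t)}(x_t)=t$. For a subtree $S$ let $X_S=\{x_t:t\in S\}$, a set of size $\aleph_2$. It suffices to show that an embedding $f:X_S\to X_{S'}$ yields a club map from $S$ to $S'$.

Let $\alpha=N\cap\oo_2$, where $N\supseteq\omg$ is an elementary submodel of $H(\oo_3)$ of size $\aleph_1$ that contains these objects. Such $\alpha$ include a club. We have $x_t<\alpha$ iff $\htt(t)<\alpha$, so $S_\alpha=\{c_\alpha(x):x\in X_S\setminus\alpha\}$, and likewise for $S'$. Also $f(x)<\alpha$ iff $x<\alpha$. Put $\varphi(c_\alpha(x))=c_\alpha(f(x))$ for $x\in X_S\setminus\alpha$.

To see that $\varphi$ is well defined, suppose that $x,y\in X_S\setminus\alpha$ and $f(x)\prec e\prec f(y)$ with $e<\alpha$. The set $\{z\in X_S:f(z)\prec e\}$ is in $N$, so it has a cofinal subset contained in $\alpha$. Hence $x\prec z\prec y$ for some $z<\alpha$, and $c_\alpha(x)\ne c_\alpha(y)$. Clearly $\varphi$ preserves levels and order.
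\end{proof}

\section{Forcing subtrees of Aronszajn trees}\label{sec:forcing}

Let $V$ satisfy GCH. Fix $j:V\to M$ with critical point $\kappa$, such that $j(\kappa)>\kappa^+$ and $M$ is closed under $\kappa^+$-sequences. Let $K$ be generic for $\mathrm{Col}(\omg,{<}\kappa)$ and let $W=V[K]$. In $W$ we have $\kappa=\oo_2$, GCH and $\diamondsuit$, and hence also $\diamondsuit(S^2_0)$ \cite{gregory}. Fix in $W$:
\begin{itemize}
\item a $\diamondsuit$-sequence on $\omg$;
\item stationary sets $E_\xi\subseteq S^2_0$ $(\xi<\kappa^+)$ with pairwise bounded intersections (take the sets on which a $\diamondsuit(S^2_0)$-sequence guesses distinct subsets of $\kappa$);
\item a list $(z_\nu)_{\nu<\kappa}$ of the subsets of $\kappa\times\omg$ of size at most $\aleph_1$.
\end{itemize}
From now on a \emph{tree} is a Hausdorff $\aleph_2$-Aronszajn tree $T$ with $T_\alpha\subseteq\{\alpha\}\times\omg$. The next definition is made in any extension of $W$ with the same $\omg$-sequences of ordinals.

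\begin{dfn}
Let $T$ be a tree and $E\subseteq S^2_0$. A \emph{stem} of \emph{height} $\delta<\kappa$ is a pair $(\delta,u)$, where $u\subseteq T_{<\delta}$ has at most one node on each level, and every level $\alpha$ occupied by $u$ satisfies
\begin{equation}\label{eq:stem}
\alpha\in E\quad\text{and}\quad u\uhr\beta\in\{z_\nu:\nu<\alpha\}\text{ for all }\beta<\alpha.
\end{equation}
A \emph{promise} is a pair $(C,F)$, where $C\subseteq\kappa$ is a club and $F:\kappa\times\omg\to\omg$. A set $u\subseteq T$ \emph{obeys} $(C,F)$ \emph{from $\delta$ to $\delta'$} if
\begin{enumerate}[(i)]
\item every level in $[\delta,\delta')$ that is occupied by $u$ belongs to $C$, and
\item if $\beta\in(\delta,\delta']$ has cofinality $\omg$ and $(\beta_k)_{k<\omg}$ is continuous, nondecreasing and cofinal in $\beta$, then for club many $k$, no node $(\beta,\nu)$ with $\nu<F(\beta,k)$ lies above a node of $u$ of level $>\beta_k$.
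\end{enumerate}
The poset $\QQ(T,E)$ consists of the triples $(\delta,u,\mathcal P)$, where $(\delta,u)$ is a stem and $\mathcal P$ is a set of at most $\aleph_1$ promises. We put $(\delta',u',\mathcal P')\le(\delta,u,\mathcal P)$ if $\delta'\ge\delta$, $u'\uhr\delta=u$, $\mathcal P'\supseteq\mathcal P$, and $u'$ obeys each member of $\mathcal P$ from $\delta$ to $\delta'$.
\end{dfn}

Clause (ii) does not depend on the choice of $(\beta_k)_{k<\omg}$. A condition can always be extended by adding promises, or by raising its height without adding nodes. A decreasing $\oo$-sequence has the infimum $(\sup\delta_n,\bigcup u_n,\bigcup\mathcal P_n)$.

In $W$, let $(\PP_\xi,\dot\QQ_\xi)_{\xi<\kappa^+}$ be an iteration with supports of size at most $\aleph_1$, where $\dot\QQ_\xi=\QQ(\dot T_\xi,E_\xi)$ and $\dot T_\xi$ is a $\PP_\xi$-name for a tree. The recursion continues as long as no $\omg$-sequences have been added. We identify names that are forced to be equal. Every $\PP_\xi$ is countably closed, with coordinatewise infima. We will use the standard fact that $p$ belongs to a generic filter $G$ iff $p(\xi)[G_\xi]\in G(\xi)$ for all $\xi$. Let $U_\xi$ be the union of the sets $u$ that occur in $G(\xi)$.

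Call $p$ \emph{flat} if $p\uhr\xi$ decides the stem of $p(\xi)$ for all $\xi$. Two flat conditions whose stems agree on their common support have a common extension with no change of stems: unite the sets of promises. If $\PP_\xi$ adds no $\omg$-sequences, then its flat conditions are dense. To see this, decide all the stems, repeat $\oo$ times and take the infimum. The $\Delta$-system lemma then shows that $\PP_\xi$ is $\kappa^+$-c.c. Counting names, we get $|\PP_\gamma|\le\kappa^+$ for every stage $\gamma$ that is defined.

\begin{thm}\label{thm:dist}
Let $\gamma<\kappa^+$. If no $\PP_\xi$ with $\xi<\gamma$ adds $\omg$-sequences of ordinals, then neither does $\PP_\gamma$.
\end{thm}

We postpone the proof and first derive the main results.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:trees}]
By Theorem \ref{thm:dist} the iteration reaches $\PP=\PP_{\kappa^+}$. Flat conditions are dense in $\PP$, so it is $\kappa^+$-c.c. Hence each subset of $\kappa$, and each $\omg$-sequence of ordinals, appears at an intermediate stage. Thus $\PP$ adds no $\omg$-sequences and preserves cardinals and GCH. By bookkeeping, we arrange that every tree of $W[G]$ equals $T_\xi$ for $\kappa^+$ many $\xi$.

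Some condition in $G(\xi)$ contains the promise $(\kappa,F)$ with $F(\beta,k)=k$. So for all large $\beta$ of cofinality $\omg$ and all $t\in(T_\xi)_\beta$, the nodes of $U_\xi$ below $t$ have levels bounded in $\beta$. By Fodor's lemma, there is $\alpha_\xi<\kappa$ such that
\[S^\xi=\{t\in T_\xi:\text{there is no }v\le t\text{ in }U_\xi\text{ with }\htt(v)\ge\alpha_\xi\}\]
is a subtree. We show that if $\zeta\ne\xi$ and $T_\zeta=T_\xi$, then there is no club map from $S^\zeta$ to $S^\xi$. By Proposition \ref{prop:lines}, this proves both theorems.

Suppose that $p$ decides $\alpha_\zeta$ and $\alpha_\xi$, and forces that $\dot T_\zeta=\dot T_\xi$ and that $\dot\varphi$ is such a map on the club $\dot C$. Take a countable elementary submodel $N$ that contains all this, with $\alpha=\sup(N\cap\kappa)\in E_\xi$. Then $\alpha\notin E_\zeta$. Let $q$ be the infimum of an $N$-generic sequence below $p$. This condition decides the tree, $U_\zeta$, $\dot C$ and $\dot\varphi$ below $\alpha$, and forces that $\alpha$ is a limit point of $\dot C$. Moreover, $q\uhr\xi$ forces that $q(\xi)$ has the form $(\alpha,u,\mathcal P)$, that $\alpha$ lies in every club mentioned in $\mathcal P$, and that \eqref{eq:stem} holds for $\alpha$ and $u$.

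Extend $q$ on the coordinates below $\xi$ to decide $\dot T_\xi$ up to and including level $\alpha$. As $U_\zeta$ does not occupy $\alpha$, this decides level $\alpha$ of $S^\zeta$. Pick a node $t$ on that level. The tree is Hausdorff, so $v=\dot\varphi(t)$ is decided too. Now replace $q(\xi)$ by $(\alpha+1,u\cup\{v\},\mathcal P)$. The resulting condition forces $\dot\varphi(t)\notin S^\xi$, a contradiction.
\end{proof}

\section{Reading generic filters from a collapse}\label{sec:runs}

Until the end of Section \ref{sec:dist}, fix $\gamma$ as in Theorem \ref{thm:dist} and $p^*\in\PP_\gamma$. Let $\theta=\kappa^+$ and $\Lambda=j(\kappa)$. Let $\CC$ be the poset of countable partial functions $h$ on $[\kappa,\Lambda)\times\omg$ with $h(\eta,k)<\eta$. We call $(\eta,k)$ the \emph{cell} in \emph{column} $\eta$ and \emph{row} $k$. We write $h\uhr\eta$ for the part of $h$ in the columns below $\eta$, and $\CC_\eta$ for the corresponding subposet. A generic filter is identified with its union $H$.

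Fix a surjection from $\theta$ onto $\PP_\gamma$. An ordinal below $\theta$ \emph{codes} its image, and larger ordinals code the trivial condition. The sets $A_k=\{H(\theta,i):i<k\}$, for $k<\omg$, form a continuous chain of countable sets with union $\theta$. A coordinate $\xi<\gamma$ is \emph{active at stage $k$} if $\xi\in A_k$, and \emph{passive} otherwise.

In the following procedure, each coordinate is given some branches of its tree. It then builds a decreasing sequence of conditions from a new column of $H$, while keeping new nodes off those branches.

\begin{dfn}\label{dfn:run}
Work in a countably closed forcing extension of $W[H]$, possibly a trivial one. A \emph{run of length $\ell\le\gamma$} is a sequence $R=(\eta_\xi,x_\xi)_{\xi<\ell}$ with the following properties for each $\xi<\ell$. Here $b(I)=\sup(\{\theta+1\}\cup\{\eta_\zeta+1:\zeta\in I\})$.
\begin{enumerate}[(R1)]
\item $b(\{\zeta:\zeta<\xi\})<\eta_\xi<\Lambda$.
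\item $R\uhr(\xi+1)\in W[H\uhr\eta_\xi]$.
\item The filter $g_\xi$ defined below is $\PP_\xi$-generic over $W$, and $x_\xi=(x_{\xi,i,m})_{i<\omg,m<\oo}$ is a family of cofinal branches of $\dot T_\xi[g_\xi]$.
\end{enumerate}
The run determines $\PP_\xi$-names $q_{\xi,k}\in W$, for $k<\omg$, for a decreasing sequence in $\dot\QQ_\xi$. We start with $q_{\xi,0}=p^*(\xi)$ and take infima at limit stages. At stage $k$, the coordinate $\xi$ \emph{reads} the condition $r$ coded by $H(\eta_\xi,k)$ if it is active, and by $H(b(A_k\cap\xi),k)$ if it is passive.

A passive coordinate always \emph{accepts} $r$. For an active one, let $\delta$ be the height of $q_{\xi,k}[g_\xi]$ and let $u$ be the set of nodes in the stem of $r(\xi)[g_\xi]$. Then $\xi$ accepts $r$ iff
\begin{itemize}
\item no node of $u$ of level $\ge\delta$ lies on a branch $x_{\xi,i,m}$ with $i<k$, and
\item no node of $u$ of level $>\delta$ lies on a branch $x_{\xi,k,m}$.
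\end{itemize}
If $r$ is accepted, then $q_{\xi,k+1}$ is the name for ``$r(\xi)$ if this extends $q_{\xi,k}$, and $q_{\xi,k}$ otherwise''. If not, then $q_{\xi,k+1}=q_{\xi,k}$. Finally, let $p_k=(q_{\xi,k})_{\xi<\ell}$, and for $\xi\le\ell$ let $g_\xi$ be the filter generated by $\{p_k\uhr\xi:k<\omg\}$.
\end{dfn}

Each $p_k$ is a condition in $W$. Indeed, it is computed from countably many objects of $W$: the sets $A_i$ for $i\le k$, the columns and decisions of the coordinates in $A_k$, and the cells read before stage $k$. Note also that what happens at the coordinates $\le\xi$ depends only on $R\uhr(\xi+1)$ and $H\uhr(\eta_\xi+1)$.

\begin{thm}\label{thm:run}
For every run of length $\ell\le\gamma$, the filter $g_\ell$ is $\PP_\ell$-generic over $W$.
\end{thm}

This is proved in Section \ref{sec:aligned}. The proof uses approximations to runs that lie in $W$.

\begin{dfn}
A \emph{position} $\pi$ consists of the following objects of $W$:
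\begin{itemize}
\item a countable set $a\subseteq\gamma$ of \emph{heads}, which determines the \emph{length} $\ell=\sup\{\xi+1:\xi\in a\}$;
\item an ordinal $\eta_\xi$ and a nice $\CC_{\eta_\xi}$-name $\tau_\xi$ for each head $\xi$;
\item conditions $h\in\CC_{b(a)}$ and $p\in\PP_\ell$, and a bounded function $s:\ell\to\omg$.
\end{itemize}
The \emph{current cell} of $\zeta<\ell$ is $(\eta_\zeta,s(\zeta))$ if $\zeta\in a$, and $(b(a\cap\zeta),s(\zeta))$ otherwise. We require the following.
\begin{enumerate}[(P1)]
\item $h$ forces that there is a run $R$ of length $\ell$ such that, for each head $\xi$, we have $R\uhr(\xi+1)=\tau_\xi$ and the $\xi$th column of $R$ is $\eta_\xi$.
\item $h$ forces that in this run, for each $\zeta<\ell$, we have $q_{\zeta,s(\zeta)}=p(\zeta)$; and at stage $s(\zeta)$ the coordinate $\zeta$ reads its current cell, and is active iff it is a head.
\item For each $\zeta<\ell$, the domain of $h$ contains no cell $(\eta,k)$ with $\eta\in J(\zeta)$ and $k\ge s(\zeta)$. Here $J(\zeta)=\{\eta_\zeta\}$ if $\zeta\in a$, and otherwise $J(\zeta)=[b(a\cap\zeta),\eta_\xi)$ for the least head $\xi>\zeta$.
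\end{enumerate}
\end{dfn}

We write $a^\pi,h^\pi,p^\pi,s^\pi$ for the components. A run \emph{follows} $\pi$ if $h^\pi\subseteq H$ and $R\uhr(\xi+1)=\tau_\xi[H]$ for all heads $\xi$. We say that $\pi$ \emph{puts $t$ on $x_{\xi,i,m}$} if $h^\pi$ forces $t\in x_{\xi,i,m}$ in the run of (P1).

We write $\pi'\le\pi$ if $h^{\pi'}\supseteq h^\pi$, every head $\xi$ of $\pi$ is a head of $\pi'$ with the same $\eta_\xi$ and $\tau_\xi$, and $s^{\pi'}\ge s^\pi$ on $\dom s^\pi$. By (P2), $p^{\pi'}$ then extends $p^\pi$.

The \emph{restriction} $\pi\uhr\xi$ is the position with heads $a\cap\xi$ and collapse part $h\uhr b(a\cap\xi)$. Its length may be less than $\xi$. Suppose that $\sigma\le\pi\uhr\xi$ has the same length as $\pi\uhr\xi$. Then $h^\sigma$ lives below column $b(a\cap\xi)$, so we can substitute $\sigma$ for $\pi\uhr\xi$ in $\pi$. The result is a position $\sigma\cat\pi\le\pi$.

\begin{lemma}
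A decreasing sequence $(\pi_n)_{n<\oo}$ of positions has a \emph{limit}. This is the position obtained by taking the unions of the $a^{\pi_n}$ and of the $h^{\pi_n}$, the pointwise supremum of the $s^{\pi_n}$, and the infimum of the $p^{\pi_n}$.
\end{lemma}

\begin{proof}
(P1) is clear. (P2) holds because $q_{\zeta,k}$, $A_k$ and $b(A_k\cap\zeta)$ are continuous in $k$. For (P3), note that for all large $n$ the set $J(\zeta)$ of the limit is contained in that of $\pi_n$, and $s(\zeta)\ge s^{\pi_n}(\zeta)$.
\end{proof}

\begin{lemma}\label{lm:close}
Let $\theta<\eta\le\Lambda$ and let $\dot{\mathbb A}$ be a $\CC_\eta$-name for a countably closed poset. Suppose that $c\in\CC_\eta*\dot{\mathbb A}$ forces that $\dot R$ is a run of length $\ell$ with columns below $\eta$. Then there are $c'=(h,\dot c)\le c$, an arbitrarily large $k<\omg$, a condition $p\in\PP_\ell$ and a position $\pi$ such that:
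\begin{enumerate}
\item $h$ uses only rows below $k$, $h^\pi=h\uhr b(a^\pi)$, and $s^\pi$ is constantly $k$;
\item $c'$ forces that $\dot R$ follows $\pi$, that $a^\pi=A_k\cap\ell$, and that $p_k=p$.
\end{enumerate}
If $c$ forces that $\dot R$ follows $\sigma$, we can have $\pi\le\sigma$. If $\ell<\gamma$ and $c$ forces that $g_\ell$ is generic, we can have $p$ flat, with height above a given $\beta<\kappa$ at each head of $\pi$.
\end{lemma}

\begin{proof}
Choose decreasing $c_n$ and increasing $k_n$ such that the collapse part of $c_n$ uses only rows below $k_n$. Let $c_{n+1}$ decide $A_{k_n}$ and $p_{k_n}$. For each $\xi\in A_{k_n}\cap\ell$, let it also decide $\eta_\xi$ and force $\dot R\uhr(\xi+1)=\tau_\xi$ for some $\CC_{\eta_\xi}$-name $\tau_\xi$. This is possible by (R2) and countable closure. We keep the names that were chosen earlier or are given by $\sigma$.

Let $k=\sup k_n$, and let $c'$ be a lower bound whose collapse part $h$ is the union of the collapse parts. This determines $\pi$ and $p$. The statements in (P1) and (P2) are forced by $c'$ and concern only $W[H\uhr b(a^\pi)]$, so $h^\pi$ forces them.

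For the last assertion, make $c_{n+1}$ also force that $p_{k_{n+1}}\le r_n\le p_{k_n}$, for a flat $r_n$ whose heights on $A_{k_n}\cap\ell$ exceed $\beta$.
\end{proof}

\section{Aligning positions with a generic filter}\label{sec:aligned}

To prove Theorem \ref{thm:run}, we take a true generic filter $G$ and steer a run so that it imitates $G$ for as long as we need. The obstacle is that a node of $U_\xi$ may lie on one of the branches $x_{\xi,i,m}$. Promises let us avoid this.

In $W$, fix a large regular $\chi$ and $\MM\prec H(\chi)$ of size $\kappa$. We ask that $\kappa\subseteq\MM$, that $\MM$ be closed under $\omg$-sequences, and that it contain the sets fixed so far, including $\PP_\gamma$ and the set of positions. Fix an injective enumeration $(m_\nu)_{\nu<\kappa}$ of $\MM$, and let $\MM_\alpha=\{m_\nu:\nu<\alpha\}$.

Let $G$ be generic over $W$ for a long enough initial segment of $\PP_\gamma$. For a head $\xi$ of $\pi$, let $\delta_\xi(\pi)$ be the height of $p^\pi(\xi)[G_\xi]$. We say that $\pi$ is \emph{above $\beta$} if $\delta_\xi(\pi)>\beta$ for all heads $\xi$. A level $\alpha$ is \emph{pending at $\xi$} if $\alpha\ge\delta_\xi(\pi)$ and $U_\xi$ occupies $\alpha$.

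\begin{dfn}
We define alignment, and promises $(C_\xi,F_\xi)\in W[G_\xi]$ for $\xi<\gamma$, by simultaneous recursion. A position $\pi$ is \emph{aligned} if $\pi\in\MM$, $p^\pi\in G$, and for each head $\xi$:
\begin{enumerate}[({A}1)]
\item $U_\xi$ obeys $(C_\xi,F_\xi)$ from $\delta_\xi(\pi)$ to every larger height;
\item $\pi\uhr(\xi+1)\in\MM_\alpha$ whenever $\alpha$ is pending at $\xi$.
\end{enumerate}
Let $\fA_\xi\in W[G_\xi]$ be the expansion of $(\MM,\in)$ by the enumeration, constants for the fixed sets, and predicates for $G_\xi\cap\MM$ and for the aligned positions of length at most $\xi$. Let $N_\xi(\beta,k)$ be the countable elementary submodel of elements definable in $\fA_\xi$ from $\beta$ and ordinals $\le k$. Put
\[C_\xi=\{\alpha<\kappa:\MM_\alpha\prec\fA_\xi\},\qquad F_\xi(\beta,k)=N_\xi(\beta,k)\cap\omg.\]
\end{dfn}

We will use the following observations freely.

\begin{enumerate}[(O1)]
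\item $\fA_\xi$ has a definable well order. As $\PP_\xi$ is $\kappa^+$-c.c., $G_\xi\cap\MM$ meets every dense set in $\MM$. So the value of a $\PP_\xi$-name in $\MM$ for an element of $W$ is definable from the name. For $\zeta<\xi$, both $\fA_\zeta$ and $U_\zeta$ are definable in $\fA_\xi$ from $\zeta$.
\item If (A1) holds, then every level $\alpha$ pending at $\xi$ lies in $C_\xi$. For such $\alpha$ we have $\MM_\alpha\cap\kappa=\alpha>\omg$. If $\beta<\alpha$, then $\MM_\alpha$ contains all countable sequences from $\MM_\beta$ by CH, and it contains $U_\xi\uhr\beta$ by \eqref{eq:stem}.
\item Let $\pi\in\MM$, and suppose that $r\le p^\pi$ has the same stems as $p^\pi$ at the heads. Take $\nu$ such that $\MM_\nu$ contains all restrictions of $\pi$. Add the promise $(C_\xi\setminus\nu,F_\xi)$ to $r(\xi)$ for each head $\xi$. The resulting condition forces that $\pi$ is aligned.
\end{enumerate}

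Our main task is the following.

\begin{lemma}\label{lm:main}
Let $\ell\le\gamma$, let $G$ be $\PP_\ell$-generic over $W$, and let $\beta<\kappa$. Every aligned position of length $\ell$ has an aligned extension of length $\ell$ that is above $\beta$.
\end{lemma}

The proof is by induction on $\ell$. We first draw consequences from the induction hypothesis.

\begin{lemma}\label{lm:realize}
Assume Lemma \ref{lm:main} for $\ell$. Suppose that $\pi$ has length $\ell$ and $r\in\PP_\ell$ forces that $\pi$ is aligned. Then there is $h\supseteq h^\pi$ in $\CC_{b(a^\pi)}$ such that, whenever $h\subseteq H$, every run that follows $\pi$ has $r\in g_\ell$.
\end{lemma}

\begin{proof}
Take a generic $G\ni r$. Choose decreasing $r_n\in G$ and decreasing aligned $\pi_n$ of length $\ell$, starting from $r$ and $\pi$, as follows. By Lemma \ref{lm:main}, pick $\pi_{n+1}$ so that $\delta_\xi(\pi_{n+1})$ exceeds the height of $r_n(\xi)$ for each head $\xi$ of $\pi_n$. Then pick $r_{n+1}\le r_n,p^{\pi_{n+1}}$ that forces these countably many inequalities.

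The infimum $r_\oo$ and the limit $\pi_\oo$ lie in $W$, and $r_\oo\le p^{\pi_\oo}$. For each head $\xi$ of $\pi_\oo$, the condition $r_\oo\uhr\xi$ forces that $r_\oo(\xi)$ and $p^{\pi_\oo}(\xi)$ have the same stem. By (P3) we can extend $h^{\pi_\oo}$ to $h$ by writing a code for $r_\oo$ in all the current cells of $\pi_\oo$.

If $h\subseteq H$, then a run that follows $\pi$ also follows $\pi_\oo$, by (P1). Fix $k$ above all values of $s^{\pi_\oo}$. We show $p_k\uhr\zeta\le r_\oo\uhr\zeta$ by induction on $\zeta\le\ell$. Limit steps are trivial. If this holds for $\zeta<\ell$, then $r_\oo\uhr\zeta\in g_\zeta$. At stage $s^{\pi_\oo}(\zeta)$ the coordinate $\zeta$ reads $r_\oo$. It accepts, because either it is passive or no new node is proposed. Since $r_\oo\uhr\zeta$ forces $r_\oo(\zeta)\le p^{\pi_\oo}(\zeta)$, it forces $q_{\zeta,k}\le r_\oo(\zeta)$.
\end{proof}

The last induction continues through further passive coordinates. Precisely:
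\begin{quote}
$(*)$ Let $\ell\le\xi$ and $r\in\PP_\xi$, and consider a run of length at least $\xi$ with $r\uhr\ell\in g_\ell$. Suppose that each $\zeta\in[\ell,\xi)$ reads $r$ at a stage $s(\zeta)$ at which it is passive, that $r\uhr\zeta$ forces $r(\zeta)\le q_{\zeta,s(\zeta)}$, and that $s$ is bounded. Then $r\in g_\xi$.
\end{quote}

A position $\rho$ of length $\xi+1$ is \emph{prepared} if $\rho\in\MM$, $p^\rho\uhr\xi\in G_\xi$, and $\rho\uhr\xi$ is aligned. This notion is definable in $\fA_\xi$. We write $\rho'\le^*\rho$ if $\rho'\le\rho$ has length $\xi+1$ and $s^{\rho'}(\xi)=s^\rho(\xi)$. In that case $p^{\rho'}(\xi)=p^\rho(\xi)$.

\emph{In the next three lemmas, we assume Lemma \ref{lm:main} for all lengths $\le\xi$.}

\begin{lemma}\label{lm:ext}
Let $\rho$ be prepared of length $\xi+1$, let $\beta<\kappa$, and let $D\in\MM$ be dense open in $\CC_{\eta_\xi}$. There is a prepared $\rho'\le^*\rho$ such that
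\begin{enumerate}
\item $\rho'\uhr\xi$ is above $\beta$ and $h^{\rho'}\uhr\eta_\xi\in D$;
\item $p^{\rho'}\uhr\xi$ decides the stem of $p^\rho(\xi)$ and the restriction of $\dot T_\xi$ to the levels $\le\beta$.
\end{enumerate}
\end{lemma}

In any run that follows $\rho'$, the objects in (2) have the same values under $g_\xi$ as under $G_\xi$.

\begin{proof}
We argue by density in $W$. Let $r\le p^\rho\uhr\xi$ be any condition in $\PP_\xi$ that forces that $\rho\uhr\xi$ is aligned and decides the objects in (2). It suffices to find an extension of $r$ that forces the conclusion.

Let $\ell$ be the length of $\rho\uhr\xi$. Apply Lemma \ref{lm:realize} to $\rho\uhr\xi$ and $r\uhr\ell$. Unite the result with $h^\rho\uhr\eta_\xi$, and write a code for $r$ in the current cells of the coordinates in $[\ell,\xi)$. By $(*)$, this condition of $\CC_{\eta_\xi}$ forces $r\in g_\xi$ for the run $\tau_\xi\uhr\xi$. Extend it to a member of $D$ that decides a stage $k$ with $p_k\le r$.

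Now apply Lemma \ref{lm:close} to this run, with $\sigma=\rho\uhr\xi$ and with a stage above $k$ and all values of $s^\rho$. Its last clause applies, since $g_\xi$ is generic by (R3). Use the outcome on the coordinates below $\xi$, and keep the data of $\rho$ at $\xi$. We obtain a position $\rho_1\le^*\rho$ with $h^{\rho_1}\uhr\eta_\xi\in D$, such that $p^{\rho_1}\uhr\xi\le r$ is flat and has heights $>\beta$ at the heads below $\xi$.

The set of heads of $\rho_1$ and the sequence of stems of $p^{\rho_1}\uhr\xi$ belong to $\MM$, by closure under $\omg$-sequences. By elementarity there is $\rho'\le^*\rho$ in $\MM$ with the same heads, such that $h^{\rho'}\uhr\eta_\xi\in D$, (2) holds, and $p^{\rho'}\uhr\xi$ is flat with the same stems. Then $p^{\rho_1}\uhr\xi$ and $p^{\rho'}\uhr\xi$ have a common extension with these stems. By (O3), a further extension forces that $\rho'\uhr\xi$ is aligned.
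\end{proof}

\begin{lemma}\label{lm:ops}
Let $\pi$ be aligned and let $\xi$ be a head of $\pi$. All extensions below keep the length.
\begin{enumerate}
\item Let $\rho\le^*\pi\uhr(\xi+1)$ be prepared. Suppose that it is definable in $\fA_\xi$ from $\pi\uhr(\xi+1)$ and ordinals that lie below every level pending at a head $\ge\xi$. Then $\rho\cat\pi$ is aligned.
\item If no level $\le\beta$ is pending at a head $\ge\xi$, then $\pi$ has an aligned extension above $\beta$.
\item Let $i<\omg$ and $m<\oo$. There is a level $\beta_0$, definable in $\fA_\xi$ from $\pi\uhr(\xi+1)$, $i$ and $m$, with the following property. Suppose that $\sigma$ is aligned, has $\xi$ as a head and is above $\beta_0$, and let $i'<\omg$, $m'<\oo$. Then there are distinct nodes $t,t'$ on level $\beta_0$ of $T_\xi$, an aligned extension of $\pi$ that puts $t$ on $x_{\xi,i,m}$, and an aligned extension of $\sigma$ that puts $t'$ on $x_{\xi,i',m'}$.
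\end{enumerate}
\end{lemma}

In the situation of (3), we say that the two extensions \emph{separate} $(\xi,i,m,i',m')$ at level $\beta_0$.

\begin{proof}
(1) Only (A2) at the heads $\zeta\ge\xi$ needs checking. If $\alpha$ is pending at $\zeta$, then $\MM_\alpha\prec\fA_\zeta$ contains $\pi\uhr(\zeta+1)$, hence also $\xi$, and it contains the other parameters. So it contains $(\rho\cat\pi)\uhr(\zeta+1)$.

(2) By (1), applied to the least witness to Lemma \ref{lm:ext}, we may assume that $\pi\uhr\xi$ is above $\beta$. For each head $\zeta\ge\xi$, consider the name for $p^\pi(\zeta)$ with its height $\delta$ raised to $\max(\delta,\beta+1)$ and no new nodes. Write the least code for it in the current cell of $\zeta$, and increase $s^\pi(\zeta)$ by one. Acceptance is forced, so we get a position. Its condition is in $G$, because no level $\le\beta$ was pending. (A2) follows as in (1).

(3) Let $Z\in W[G_\xi]$ be the set of nodes of $T_\xi$ that some prepared $\rho\le^*\pi\uhr(\xi+1)$ puts on $x_{\xi,i,m}$. By Lemma \ref{lm:ext}, any two levels contain comparable members of $Z$. If $Z$ had just one node on each level, it would therefore be a cofinal branch of $T_\xi$. So it has two nodes on some least level $\beta_0$. By (1), applied to least witnesses, each of two such nodes is put on $x_{\xi,i,m}$ by an aligned extension of $\pi$. By Lemma \ref{lm:ext} and (1), some aligned extension of $\sigma$ puts a node $t'$ of level $\beta_0$ on $x_{\xi,i',m'}$. Choose $t\ne t'$ from the two.
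\end{proof}

We say that $\pi$ is \emph{safe up to $\beta$ at} the head $\xi$ if the following holds. Let $v\in U_\xi$ have level $\alpha\in[\delta_\xi(\pi),\beta]$ and let $m<\oo$. Suppose that either $i<s^\pi(\xi)$, or $i=s^\pi(\xi)$ and $\alpha>\delta_\xi(\pi)$. Then $\pi$ puts on $x_{\xi,i,m}$ a node of level $\le\beta$ that is incomparable with $v$ in $T_\xi$.

\begin{lemma}\label{lm:absorb}
Let $\rho$ be prepared of length $\xi+1$, with $p^\rho\in G$ and $\delta_\xi(\rho)\le\beta$. Suppose that, at $\xi$, the position $\rho$ is safe up to $\beta$, satisfies (A1), and satisfies (A2) for the pending levels $>\beta$. Then $\rho$ has an aligned extension of length $\xi+1$ above $\beta$ that is definable in $\fA_\xi$ from $\rho$, $\beta$ and $U_\xi\uhr(\beta+1)$.
\end{lemma}

\begin{proof}
Take the least $\rho'$ given by Lemma \ref{lm:ext} for $\beta$. Let $\mathcal P$ name the set of promises of $p^\rho(\xi)$. In the current cell of $\xi$, write the least code for the condition with $\xi$th coordinate $(\beta+1,U_\xi\uhr(\beta+1),\mathcal P)$, read as trivial if this is not a condition. By safety and Lemma \ref{lm:ext}(2), acceptance is forced. So increasing the stage at $\xi$ by one gives a position. It is above $\beta$, its condition is in $G$, and it is definable as stated. By (O2) it satisfies (A2) at $\xi$.
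\end{proof}

A limit of aligned positions need not be aligned, or even safe, since $U_\xi$ may have a node at the limit level. But the sets $E_\xi$ are almost disjoint, so only one such node matters, and it cannot spoil two separated attempts.

\begin{lemma}\label{lm:limit}
For $\ve<2$, let $\pi^\ve$ be the limit of a decreasing sequence $(\pi^\ve_n)_{n<\oo}$ of aligned positions. Suppose that both limits have length $\ell>0$ and that Lemma \ref{lm:main} holds below $\ell$. Let $\alpha<\kappa$ be such that
\begin{enumerate}[(a)]
\item $\pi^\ve_n\uhr(\xi+1)\in\MM_\alpha$ for all heads $\xi$ of $\pi^\ve_n$, and $\delta_\xi(\pi^\ve)=\alpha$ for all heads $\xi$ of $\pi^\ve$;
\item if $\xi$ is a common head, $i_\ve<s^{\pi^\ve}(\xi)$ and $m_\ve<\oo$, then $\pi^0,\pi^1$ separate $(\xi,i_0,m_0,i_1,m_1)$ at a level below $\alpha$.
\end{enumerate}
Then one of the limits is safe up to $\alpha$ at every head, and has an aligned extension of length $\ell$ above $\alpha$.
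\end{lemma}

\begin{proof}
Both limits lie in $\MM$, have their conditions in $G$, and satisfy (A1). By (a) and (O2), they satisfy (A2) for all pending levels $>\alpha$.

Suppose that $U_\xi$ has a node $v$ on level $\alpha$, where $\xi$ is a head of one of the limits. Then $\alpha\in C_\xi$, so by (a) all heads of both limits lie in $\MM_\alpha$. For any other such head $\zeta$ we get $\sup(E_\xi\cap E_\zeta)<\alpha$, and so $U_\zeta$ does not occupy $\alpha$. Thus $v$ is the only possible obstacle to safety. If $\xi$ is not a common head, then one of the limits is safe. Otherwise, suppose that $\pi^0$ is unsafe, as witnessed by $i_0,m_0$. For any $i_1<s^{\pi^1}(\xi)$ and $m_1$, take the distinct nodes $t_0,t_1$ given by (b). Then $t_0<v$, so $t_1$ is incomparable with $v$. Hence $\pi^1$ is safe.

Let $\pi$ be a safe limit. If $\alpha$ is not pending at any head, then $\pi$ is aligned. If it is pending at $\xi$, then $\pi\uhr(\xi+1)$ is prepared, and Lemma \ref{lm:absorb} extends it to an aligned $\rho$ above $\alpha$. For each head $\zeta>\xi$, this $\rho$ is definable in $\fA_\zeta$ from $\pi\uhr(\zeta+1)$, $\xi$ and $\alpha$. So $\rho\cat\pi$ is aligned. In both cases no level $\le\alpha$ remains pending, and Lemma \ref{lm:ops}(2) finishes the proof.
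\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:main}]
The case $\ell=0$ is trivial. Let $\ell>0$, assume the lemma below $\ell$, and work in $W[G]$. Suppose that $\beta$ is the least ordinal for which the lemma fails, and that it fails for $\pi_0$. Let $\mathcal S$ be the set of aligned extensions of $\pi_0$ of length $\ell$.

Let $\pi\in\mathcal S$ and let $\xi$ be a head. By Lemma \ref{lm:ops}(2), some level $\alpha\le\beta$ is pending at a head $\zeta\ge\xi$. Then $\pi\uhr(\xi+1)\in\MM_\alpha\prec\fA_\zeta$. Consequently:
\begin{equation}\label{eq:small}
\pi\uhr(\xi+1)\in\MM_\beta,\text{ and }\delta_\xi(\pi)\text{ and the levels }\beta_0\text{ of Lemma \ref{lm:ops}(3) are below }\beta.
\end{equation}
By minimality, $\pi$ has extensions in $\mathcal S$ above any $\beta'<\beta$. It follows that $\beta$ is a limit ordinal.

A \emph{task} is a tuple $(\xi,i_0,m_0,i_1,m_1,\beta')$ with $\xi\in\gamma\cap\MM_\beta$, $i_\ve<\omg$, $m_\ve<\oo$ and $\beta'<\beta$. Let $Y$ consist of all tasks, and of all positions $\pi$ of nonzero length with $\pi\uhr(\xi+1)\in\MM_\beta$ for every head $\xi$. Then $\mathcal S\subseteq Y$ and $|Y|=\aleph_1$. Fix a bijection $e:\omg\to Y$ that is definable in $\fA_0$ from $\beta$.

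By \eqref{eq:small}, minimality and Lemma \ref{lm:ops}(3), there is $\Phi:Y^3\to Y^2$ with the following property. Given two members of $\mathcal S$ and a task, $\Phi$ returns extensions of them in $\mathcal S$ that are above $\beta'$. If $\xi$ was a common head, then these extensions also separate $(\xi,i_0,m_0,i_1,m_1)$ at a level below $\beta$. On other inputs, let $\Phi$ return its first two arguments.

Countably closed forcing preserves $\diamondsuit$-sequences. So there is a countable elementary submodel $N$, containing all of the above, such that at $k=N\cap\omg$ our $\diamondsuit$-sequence guesses the restriction to $k$ of the copy of $\Phi$ under $e$. Note that $N\cap Y=e[k]$. List $k$ in type $\oo$ with infinite repetitions, using the least such list in $\MM$. Starting from $(\pi_0,\pi_0)$, apply $\Phi$ along the corresponding list of $e[k]$. This gives two decreasing sequences in $\mathcal S\cap N$ that satisfy the hypotheses of Lemma \ref{lm:limit} with $\alpha=\sup(N\cap\beta)$.

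If $\cf\beta=\oo$, then $\alpha=\beta$, and Lemma \ref{lm:limit} contradicts the choice of $\pi_0$. So $\cf\beta=\omg$. Let $\pi$ be the limit that is safe up to $\alpha$, and write $N_\zeta=N_\zeta(\beta,k)$ for $\zeta<\ell$. The two sequences can be computed from $e$, the guess at $k$, and $e^{-1}(\pi_0)<k$. Hence
\[\pi\in N_0.\]
Each head $\xi$ of $\pi$ lies in $N$, and $U_\xi$ obeys $(C_\xi,F_\xi)$ from a height below $\beta$. A sequence $(\beta_i)_{i<\omg}$ and a club witnessing this at $\beta$ can be found in $N$. The club contains $k$, and $\beta_k=\alpha$. So for each head $\xi$ of $\pi$,
\begin{equation}\label{eq:protect}
\text{no node of }(T_\xi)_\beta\cap N_\xi\text{ lies above a node of }U_\xi\text{ of level}>\alpha.
\end{equation}

Let $I$ be the set of lengths of restrictions of $\pi$. This countable set is in $N_0$, and therefore contained in $N_0$. Thus $N_\zeta\subseteq N_{\zeta'}$ whenever $\zeta\in I$ and $\zeta\le\zeta'<\ell$. For $\zeta\in I$, a \emph{lift at $\zeta$} is an aligned extension of $\pi\uhr\zeta$ of length $\zeta$ that is above $\beta$.

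\begin{clm}
Let $\zeta_0<\zeta$ be in $I$, and let $\sigma\in N_{\zeta_0}$ be a lift at $\zeta_0$. Then some lift at $\zeta$ extends $\sigma$. If $\zeta<\ell$, there is one in $N_\zeta$.
\end{clm}

\begin{proof}
The second assertion follows from the first, since $N_\zeta\prec\fA_\zeta$. We use induction on $\zeta$.

Let $\zeta=\xi+1$, so that $\xi$ is a head of $\pi$. By induction we may assume that $\zeta_0$ is the length of $\pi\uhr\xi$. Then $\sigma\cat(\pi\uhr\zeta)$ is prepared and lies in $N_\xi$. By Lemma \ref{lm:ext} and elementarity, it has a prepared $\le^*$-extension $\rho\in N_\xi$ that puts a node of $(T_\xi)_\beta$ on each of the countably many branches $x_{\xi,i,m}$ with $i\le s^\pi(\xi)$. These nodes lie in $N_\xi$.

Now $\rho$ is safe up to $\beta$ at $\xi$. Level $\alpha$ is covered by the safety of $\pi$, and the levels in $(\alpha,\beta)$ by \eqref{eq:protect}. Level $\beta$ is unoccupied, as $\cf\beta=\omg$. Also, $\rho\in N_\xi\subseteq\MM_{\alpha'}$ for each pending $\alpha'>\beta$. So Lemma \ref{lm:absorb} gives the required lift.

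Let $\zeta$ be a limit, and choose $\zeta_0<\zeta_1<\cdots$ in $I$ converging to $\zeta$. We build two decreasing sequences of lifts $\sigma^\ve_n\in N_{\zeta_n}$ at $\zeta_n$, starting from $\sigma^0_0=\sigma^1_0=\sigma$. Step $n$ has three parts.
\begin{itemize}
\item Extend both positions to lifts at $\zeta_{n+1}$ in $N_{\zeta_{n+1}}$, by induction.
\item Separate one tuple $(\xi,i_0,m_0,i_1,m_1)$, where $\xi$ is a common head and each $i_\ve$ is at most the corresponding current stage at $\xi$.
\item Extend both positions above an ordinal $\alpha_n$. Choose $\alpha_n$ above all heights and separation levels used so far, and such that $\MM_{\alpha_n}$ contains all restrictions of $\sigma^0_n$ and $\sigma^1_n$.
\end{itemize}
The last two parts use Lemma \ref{lm:ops}(3) and Lemma \ref{lm:main} for the length $\zeta_{n+1}<\ell$. By elementarity they can be carried out in $N_{\zeta_{n+1}}$. Only countably many tuples arise, so bookkeeping takes care of all of them. Lemma \ref{lm:limit}, applied with $\sup_n\alpha_n$, gives an aligned extension of one of the two limits. This is a lift at $\zeta$.
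\end{proof}

The position $\pi\uhr0\in N_0$ is a lift at $0$, so there is a lift at $\ell$. It is a member of $\mathcal S$ above $\beta$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:run}]
Let $c\in\CC*\dot{\mathbb A}$ force that $\dot R$ is a run of length $\ell$, and let $D\subseteq\PP_\ell$ be dense. Take $c'$, $k$, $p$ and $\pi$ from Lemma \ref{lm:close}. Choose the model $\MM$ of this section so that $\pi\in\MM$. By (O3), some $r\le p$ in $D$ forces that $\pi$ is aligned.

Let $h$ be given by Lemma \ref{lm:realize} for $\pi$ and the restriction of $r$ to the length of $\pi$. Add $h$ to the collapse part of $c'$, and write a code for $r$ in the empty cell $(b(a^\pi),k)$. At stage $k$, every coordinate of $\dot R$ beyond $\pi$ is passive and reads this cell. By $(*)$, the resulting condition forces $r\in g_\ell$.
\end{proof}

\section{Adding no subsets of $\omega_1$}\label{sec:dist}

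Let $H$ be $\CC$-generic over $W$, and lift $j$ to $j:W\to W'=M[K][H]$. The model $M[K]$ is closed under $\theta$-sequences in $W$. So it contains $\PP_\gamma$, all its subsets, and all nice names for conditions and promises. The restriction of $j$ to $\PP_\gamma$ and to these names belongs to $W'$. In $W'$ we have $|\theta|=\aleph_1$ and $\cf\kappa=\omg$. The poset $j(\PP_\gamma)$ is countably closed in $W[H]$, so Theorem \ref{thm:run} applies to runs in its extensions. We write $G'$ for the generic filter of the relevant initial segment of $j(\PP_\gamma)$.

\begin{lemma}\label{lm:master}
There is $q\le j(p^*)$ in $j(\PP_\gamma)$ such that for every $\xi\le\gamma$, the condition $q\uhr j(\xi)$ forces that $j[g_\xi]\subseteq G'$, for a $W$-generic filter $g_\xi\subseteq\PP_\xi$ that contains $p^*\uhr\xi$. For $\xi<\gamma$, it also forces that $q(j(\xi))$ is a lower bound of $j[g]$, for a $W[g_\xi]$-generic filter $g\subseteq\dot\QQ_\xi[g_\xi]$ that contains $p^*(\xi)[g_\xi]$.
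\end{lemma}

\begin{proof}
Working in $W'$, we define by recursion a condition $q$ with support $j[\gamma]$ and $j(\PP_\xi)$-names for the initial segments $R\uhr\xi$ of a run. The filters $g_\xi$ will be those of this run. At a limit $\xi$, the union of the earlier segments is a run. The filter $g_\xi$ is generic by Theorem \ref{thm:run}. Also $j[g_\xi]\subseteq G'$, because this can be checked coordinatewise, and the support of $j(p)$ is the pointwise image of the support of $p$.

Suppose that we have reached $\xi<\gamma$, and let $q\uhr j(\xi)\in G'$. Lift $j$ to $j:W[g_\xi]\to W'[G']$. The tree $T=\dot T_\xi[g_\xi]$ consists of the first $\kappa$ levels of $j(T)$. In $W'[G']$, there are only $\aleph_1$ functions $k\mapsto j(F)(\kappa,k)$ with $(C,F)$ a promise from $W[g_\xi]$. Let $f:\omg\to\omg$ eventually dominate all of them. We also ask that for each $k$, the tree $j(T)$ has a node $(\kappa,\nu)$ with $\nu<f(k)$. Let $(x_{\xi,k,m})_{m<\oo}$ list the branches of $T$ that lie below such nodes.

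By elementarity, $j(\PP_\xi)$ adds no $\omg$-sequences to $W'$. So $R\uhr\xi$ and $x_\xi$ lie in $W'$. As $\CC$ is $\Lambda$-c.c. in $M[K]$, they lie in $M[K][H\uhr\eta]$ for some $\eta<\Lambda$. Let $\eta_\xi$ be the least such $\eta$ that satisfies (R1). Then $R\uhr(\xi+1)$ is a run.

By Theorem \ref{thm:run}, the conditions $q_{\xi,k}[g_\xi]=(\delta_k,u_k,\mathcal P_k)$ generate a filter $g$ that is generic over $W[g_\xi]$. In particular, $(\delta_k)_{k<\omg}$ is continuous and cofinal in $\kappa$. Put $u=\bigcup_ku_k$, and let $q(j(\xi))$ name the condition
\[\Bigl(\kappa,\ u,\ j\bigl[\textstyle\bigcup_k\mathcal P_k\bigr]\Bigr).\]

We check that it extends each $j(\delta_i,u_i,\mathcal P_i)=(\delta_i,u_i,j[\mathcal P_i])$. Let $(C,F)\in\mathcal P_i$. Below $\kappa$, the promise $j(C,F)$ agrees with $(C,F)$, so only clause (ii) at $\beta=\kappa$ remains. Take any $k$ so large that $\xi\in A_k$ and $j(F)(\kappa,k)\le f(k)$. A node of $u$ of level $>\delta_k$ was accepted at some stage $\ge k$, so it lies on no branch $x_{\xi,k,m}$. Hence it is not below any node $(\kappa,\nu)$ with $\nu<j(F)(\kappa,k)$, as required.
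\end{proof}

At limit stages the master condition gives only a covering property. We turn covering into distributivity by an $\oo$-step argument, modelled on the proof of the weak diamond in \cite{DS}.

\begin{proof}[Proof of Theorem \ref{thm:dist}]
First let $\gamma=\xi+1$. Consider $\aleph_1$ dense open subsets $D_i$ of $\dot\QQ_\xi[g_\xi]$ in $W[g_\xi]$. The condition $q(j(\xi))$ lies in every $j(D_i)$. By elementarity, $p^*(\xi)[g_\xi]$ has an extension that lies in every $D_i$. Since $p^*$ was arbitrary and $p^*\uhr\xi\in g_\xi$, it is forced that $\dot\QQ_\xi$ adds no $\omg$-sequences.

Now let $\gamma$ be a limit. For every dense $D\subseteq\PP_\gamma$ in $W$, the set $j[\PP_\gamma]\cap j(D)$ is predense below $q$. Also $j[\PP_\gamma]$ has size $\aleph_1$ in $W'$. Since $p^*$ was arbitrary, elementarity gives the following in $W$.
\begin{quote}
$(\dagger)$ For every $p\in\PP_\gamma$ and every family $\mathcal D$ of at most $\aleph_1$ dense sets, there are $p'\le p$ and $B\subseteq\PP_\gamma$ of size $\aleph_1$ such that $B\cap D$ is predense below $p'$ for all $D\in\mathcal D$.
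\end{quote}

Let $p$ force that $\dot f$ is an $\omg$-sequence of ordinals. Let $\mathcal D_0$ consist of the sets of conditions that decide $\dot f(i)$, for $i<\omg$. We construct a decreasing sequence $(r_n)_{n<\oo}$ below $p$. Given $\mathcal D_n$, obtain $r_n$ and $B_n$ from $(\dagger)$. No iterand adds $\omg$-sequences, so we can strengthen $r_n$ coordinatewise until the following holds: for all $t\in B_n$ and all $\xi$ in the support of $t$, it is forced that $r_n(\xi)$ either extends $t(\xi)$ or is incompatible with it. Let $\mathcal D_{n+1}$ consist of the sets
\[D_{t,\xi}=\{t'\in\PP_\gamma:t'\uhr\xi\text{ decides whether }r_n(\xi)\le t(\xi)\}\]
for these $t$ and $\xi$. Finally, let $r$ be the infimum of the $r_n$, and let $B=\bigcup_nB_n$.

We show by induction on $\xi\le\gamma$ that $r$ decides whether $t\uhr\xi\in\dot G_\xi$, for all $t\in B$. Limit steps are immediate. For the step from $\xi$ to $\xi+1$, let $t\in B_n$ have $\xi$ in its support. Some $t'\in B_{n+1}\cap D_{t,\xi}$ is compatible with $r$. By induction, $r$ forces $t'\uhr\xi\in\dot G_\xi$. So $r$ decides whether $r_n(\xi)\le t(\xi)$, and hence whether $t(\xi)\in\dot G(\xi)$.

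For each $D\in\mathcal D_0$, some member of $B_0\cap D$ is compatible with $r$, and so $r$ forces it into $\dot G$. Thus $r$ decides $\dot f$.
\end{proof}

\section{Closing remarks and open problems}\label{sec:problems}

\subsection*{Remarks on the large cardinal}
Our model has no $\aleph_2$-Suslin trees. Indeed, the density argument of Section \ref{sec:forcing} shows that $U_\xi$ is unbounded. Once a bounded part of $U_\xi$ is discarded, each remaining node has only countably many predecessors in it. So that set is a union of $\aleph_1$ antichains, and one of them has size $\aleph_2$. By a theorem of Rinot \cite{rinot}, GCH and the absence of $\aleph_2$-Suslin trees imply that $\aleph_2$ is weakly compact in $L$. Some large cardinal is therefore needed for our construction.

\begin{prob}
Does a weakly compact cardinal suffice for Theorem \ref{thm:main}?
\end{prob}

\subsection*{Various problems}
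We used $\diamondsuit$ in the proof of Lemma \ref{lm:main}, and $\diamondsuit$ holds in the final model. By \cite{CEM}, that model therefore has a minimal Countryman line of size $\aleph_1$.

\begin{prob}
Is it consistent with GCH that $\pm\omg$ and $\pm\oo_2$ are the only minimal linear orders of size $\aleph_1$ or $\aleph_2$?
\end{prob}

\begin{prob}
Is it consistent that every minimal linear order, of any size, is scattered?
\end{prob}

\begin{thebibliography}{99}

\bibitem{AS} U. Abraham and S. Shelah. Isomorphism types of Aronszajn trees. \emph{Israel J. Math.}, 50:75--113, 1985.

\bibitem{AG} D. Asper\'o and M. Golshani. The special Aronszajn tree property at $\aleph_2$ and GCH. Preprint, arXiv:1809.07638.

\bibitem{baum} J. E. Baumgartner. All $\aleph_1$-dense sets of reals can be isomorphic. \emph{Fund. Math.}, 79:101--106, 1973.

\bibitem{CEM} J. Cummings, T. Eisworth and J. T. Moore. On minimal non-$\sigma$-scattered linear orders. arXiv:2304.03389.

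\bibitem{DS} K. J. Devlin and S. Shelah. A weak version of $\diamondsuit$ which follows from $2^{\aleph_0}<2^{\aleph_1}$. \emph{Israel J. Math.}, 29:239--247, 1978.

\bibitem{DM} B. Dushnik and E. W. Miller. Concerning similarity transformations of linearly ordered sets. \emph{Bull. Amer. Math. Soc.}, 46:322--326, 1940.

\bibitem{eisworth} T. Eisworth. On iterated forcing at successors of regular cardinals. arXiv:math/0210162.

\bibitem{gregory} J. Gregory. Higher Souslin trees and the generalized continuum hypothesis. \emph{J. Symbolic Logic}, 41:663--671, 1976.

\bibitem{IR} T. Inamdar and A. Rinot. Walks on uncountable ordinals and non-structure theorems for higher Aronszajn lines. arXiv:2410.08757.

\bibitem{LR} H. Lamei Ramandi. A minimal Kurepa line. arXiv:2310.12834.

\bibitem{LRM} H. Lamei Ramandi and J. T. Moore. There may be no minimal non $\sigma$-scattered linear orders. arXiv:1707.05661.

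\bibitem{LS} R. Laver and S. Shelah. The $\aleph_2$-Souslin hypothesis. \emph{Trans. Amer. Math. Soc.}, 264:411--417, 1981.

\bibitem{moore} J. T. Moore. $\omega_1$ and $-\omega_1$ may be the only minimal uncountable linear orders. \emph{Michigan Math. J.}, 55:437--457, 2007.

\bibitem{rinot} A. Rinot. Higher Souslin trees and the GCH, revisited. \emph{Adv. Math.}, 311:510--531, 2017.

\bibitem{RS} A. Ros{\l}anowski and S. Shelah. The last forcing standing with diamonds. arXiv:1406.4217.

\bibitem{shalev} R. Shalev. More minimal non-$\sigma$-scattered linear orders. arXiv:2312.17062.

\bibitem{shelah} S. Shelah. \emph{Proper and improper forcing}. Second edition, Springer, 1998.

\bibitem{soukup} D. T. Soukup. Ladder system uniformization on trees I \& II. arXiv:1806.03867.

\bibitem{soukupS} D. T. Soukup. A model with Suslin trees but no minimal uncountable linear orders other than $\omega_1$ and $-\omega_1$. arXiv:1803.03583.

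\bibitem{specker} E. Specker. Sur un probl\`eme de Sikorski. \emph{Colloq. Math.}, 2:9--12, 1949.

\end{thebibliography}

\end{document}
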